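\documentclass[a4paper]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem*{remark}{Remark}
\newtheorem*{thmA}{Theorem \ref{t:main}}
\newtheorem*{thmB}{Theorem \ref{t:kelly}}

\newcommand{\cn}{\operatorname{c}}
\newcommand{\mc}{\operatorname{mc}}
\newcommand{\kw}{\operatorname{kw}}
\newcommand{\Reach}{\operatorname{Reach}}

\title{The cost of monotonicity in directed cops and robber games}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The DAG-width of a digraph is the number of cops needed to catch a visible robber without ever letting him regain ground. A basic open problem about this parameter asks whether it is bounded by any function of the number of cops needed when that restriction is dropped. We show that it is: if $k$ cops can catch the robber at all, then $O(k^2)$ cops can catch him monotonely. The proof adapts the shifting technique used to construct linked tree-decompositions. We also construct digraphs of DAG-width at most $8$ and arbitrarily large Kelly-width. This disproves a conjecture of Hunter and Kreutzer, and implies that against an inert robber the cost of monotonicity is unbounded.
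\end{abstract}

\section{Introduction}
Given a digraph $G$ and an integer $k$, the \emph{cops and robber game} is played as follows. A \emph{position} is a pair $(X,v)$, where $X$ is a set of at most $k$ vertices occupied by cops and $v \notin X$ is the vertex of the robber. At the start $X=\emptyset$ and the robber chooses $v$. In each round:
\begin{itemize}
\item the cops, who can see the robber, announce a set $X'$ of at most $k$ vertices;
\item the robber runs along a directed path in $G-(X\cap X')$, possibly trivial, from $v$ to a vertex $v' \notin X'$, and the new position is $(X',v')$.
\end{itemize}
The cops win if at some point the robber has no legal move. The \emph{territory} of the robber in position $(X,v)$ is the set of vertices reachable from $v$ in $G-X$.

\begin{defn}
A strategy for the cops is \emph{monotone} if, whenever they follow it, each territory is contained in the previous one. We write $\cn(G)$ for the least $k$ for which the cops have a winning strategy, and $\mc(G)$ for the least $k$ for which they have a monotone one.
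\end{defn}

On undirected graphs, regarded as digraphs with edges in both directions, monotonicity costs nothing.

\begin{theorem}[Seymour and Thomas \cite{ST93}]
If $G$ is an undirected graph, then $\cn(G)$ and $\mc(G)$ are both equal to one more than the tree-width of $G$.
\end{theorem}

For digraphs it is the monotone game that corresponds to a decomposition. Berwanger, Dawar, Hunter, Kreutzer and Obdr\v{z}\'alek \cite{BDHKO12} introduced \emph{DAG-width} and proved that it equals $\mc(G)$, and the reader may take this as its definition. The two numbers can now differ.

\begin{theorem}[Kreutzer and Ordyniak \cite{KO11}]\label{t:KO}
For every $\varepsilon>0$ there is a digraph $G$ with $\mc(G) > (4/3-\varepsilon)\cn(G)$.
\end{theorem}

This left the problem of whether $\mc(G)$ is bounded by any function of $\cn(G)$; see \cite{KO11,KKR14,AKKRS15}. The closest earlier result is due to Kaiser, Kreutzer and Rabinovich \cite{KKR14} (see also \cite{AKKRS15}). They introduced a relaxation called weak monotonicity, and showed that a weakly monotone winning strategy for $k$ cops can be turned into a monotone one for $O(k^2)$ cops. For arbitrary strategies we are not aware of any earlier upper bound. Our main result gives a quadratic bound with no assumption on the strategy.

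\begin{thmA}
If $k$ cops can catch the robber in a digraph $G$, then $G$ has DAG-width at most $48k^2+17k+1$.
\end{thmA}

A second game, in which the robber is invisible but may move only when a cop is about to land on him, was studied by Hunter and Kreutzer \cite{HK08}. Its monotone version characterises the \emph{Kelly-width} $\kw(G)$.\footnote{The definitions are given in Section \ref{s:app}.} They conjectured that Kelly-width and DAG-width are within a constant factor of each other. It is known that DAG-width is $O(\kw(G)^2)$ \cite{KKR14,AKKRS15}. We show that there is no bound in the other direction.

\begin{thmB}
For every $n$ there is a digraph of DAG-width at most $8$ and Kelly-width greater than $n$.
\end{thmB}

It is shown in \cite{KO11} that monotonicity can cost a constant factor in this second game too, and again the question was whether the cost is bounded. Theorem \ref{t:kelly}, together with the tools developed for Theorem \ref{t:main}, shows that it is not (Corollary \ref{c:inert}).

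Our starting point is the method by which Erde \cite{E18} constructs linked and lean tree-decompositions, which builds on \cite{T90,BD02,GGW02,DO21}. There one shifts a decomposition onto a separation of minimum order, which by submodularity makes no separation larger, and then glues two shifted decompositions together. The same two steps turn an arbitrary winning strategy into a nested family of sets with small out-boundaries. Submodularity has been used to obtain monotone strategies at least since the work of Bienstock and Seymour \cite{BS91}, and minimum cuts are also central in \cite{KKR14}.

In a digraph, however, such a family is not yet a monotone strategy, because its sets may overlap. A cop placed on the boundary of one set may lie inside another, and may have to stay there for the rest of the game. Most of our work goes into showing that these stranded cops need not accumulate. For this we uncross a second time, using a submodular function which weighs the boundary of a set against the number of cops inside it.

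Section \ref{s:back} sets up the notation and the shifting argument. In Section \ref{s:sweep} we give a strategy for confining the robber to one member of a family of overlapping sets, and in Section \ref{s:main} we use it to prove Theorem \ref{t:main}. Section \ref{s:app} contains the results on Kelly-width.

\section{Background material}\label{s:back}
\subsection{Notation}
Digraphs are finite and non-empty, and paths are directed. We write $V$ for the vertex set of the digraph $G$ under consideration. For $v \notin X$, we write $\Reach(X,v)$ for the set of vertices reachable from $v$ in $G-X$. The \emph{boundary} $\partial A$ of a set $A \subseteq V$ is the set of vertices outside $A$ that have an in-neighbour in $A$. Note that $\partial(A\cup B) \subseteq \partial A \cup \partial B$ and that $\partial \Reach(X,v) \subseteq X$. The following fact is standard.

\begin{lemma}\label{l:submod}
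For all $A,B \subseteq V$ we have $|\partial (A\cap B)| + |\partial(A\cup B)| \leq |\partial A| + |\partial B|$.
\end{lemma}
\begin{proof}
Write $\overline{A} = A \cup \partial A$. Then $\overline{A\cup B} = \overline{A}\cup\overline{B}$ and $\overline{A\cap B} \subseteq \overline{A}\cap\overline{B}$, so $|\overline{A\cap B}| + |\overline{A\cup B}| \leq |\overline{A}|+|\overline{B}|$. Now subtract $|A\cap B|+|A\cup B| = |A|+|B|$.
\end{proof}

For nodes $s,t$ of a rooted tree we write $s \leq t$ if $s=t$ or $s$ is a descendant of $t$.

\subsection{Territories}
Suppose that the robber has territory $R$, so that every vertex of $\partial R$ is occupied. We say that the cops \emph{play} a set $Z$ if they announce $\partial R \cup Z$. This takes $|\partial R\cup Z|$ cops. Since the cops on $\partial R$ stay where they are, the robber cannot leave $R$. Hence he is either caught, or his new territory $R'$ satisfies
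\begin{equation}\label{e:play}
R' \subseteq R \setminus Z \quad \text{and} \quad \partial R' \subseteq \partial R \cup Z.
\end{equation}
All the strategies that we construct for the visible robber consist of moves of this kind, and so are monotone. When describing them we will tacitly assume that the robber has not yet been caught.

\begin{lemma}\label{l:terr}
Suppose that the robber is at $v$ and has territory $R$.
\begin{enumerate}
\item[(i)] If $v \in A$ and $R \cap \partial A = \emptyset$, then $R \subseteq A$.
\item[(ii)] If $R \subseteq A \subseteq A'$, then $\partial R \subseteq A \cup \partial A$ and $\partial R \cap \partial A' \subseteq \partial A$.
\end{enumerate}
\end{lemma}
\begin{proof}
Every vertex of $R$ is reached from $v$ by a path inside $R$, and a path cannot leave $A$ without meeting $\partial A$. This gives (i). The first part of (ii) is clear, and the second follows since $\partial A'$ is disjoint from $A$.
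\end{proof}

\subsection{Nested covers}
\begin{defn}
A \emph{nested cover} of a set $A \subseteq V$ is a pair $(T,Q)$, where $T$ is a finite rooted tree in which every node has at most two children, and $Q=(Q_t : t \in V(T))$ is a family of subsets of $V$ such that:
\begin{itemize}
\item $Q_t = A$ when $t$ is the root;
\item $Q_s \subseteq Q_t$ whenever $s \leq t$;
\item for each node $t$, at most one vertex of $Q_t$ lies in no $Q_s$ with $s$ a child of $t$.
\end{itemize}
Its \emph{width} is the maximum of $|\partial Q_t|$ over all nodes $t$. A set is \emph{$k$-coverable} if it is contained in a set which has a nested cover of width at most $k$.
\end{defn}

The sets at two siblings need not be disjoint. The empty set is $k$-coverable, as is every subset of a $k$-coverable set.

\subsection{Shifting nested covers}
Given a nested cover $(T,Q)$ of $A$ and a set $X \subseteq V$, the \emph{shift of $(T,Q)$ onto $X$} is the pair $(T,Q')$ with $Q'_t = Q_t \cap X$. It is a nested cover of $A \cap X$. We say that $X$ is \emph{linked to} $A$ if $|\partial Y| \geq |\partial X|$ whenever $X \subseteq Y \subseteq X \cup A$. The next lemma is the analogue of the shifting lemma in \cite{E18}.

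\begin{lemma}\label{l:shift}
If $X$ is linked to $A$, then shifting a nested cover of $A$ onto $X$ does not increase its width.
\end{lemma}
\begin{proof}
For each node $t$ we have $X \subseteq X \cup Q_t \subseteq X \cup A$, and so $|\partial(X \cup Q_t)| \geq |\partial X|$. By Lemma \ref{l:submod} it follows that $|\partial(Q_t \cap X)| \leq |\partial Q_t|$.
\end{proof}

\begin{lemma}\label{l:glue}
Let $A_1$ and $A_2$ be $k$-coverable, let $|Z| \leq 1$, and let $A \subseteq A_1 \cup A_2 \cup Z$. If $|\partial A| \leq k$, then $A$ is $k$-coverable.
\end{lemma}
\begin{proof}
By enlarging $A_1$ and $A_2$ we may assume that they have nested covers of width at most $k$. Choose $X$ with $A \subseteq X \subseteq A_1\cup A_2 \cup Z$ and with $|\partial X|$ as small as possible. Then $|\partial X| \leq k$, and $X$ is linked to both $A_1$ and $A_2$. Shift both covers onto $X$, and make their roots the two children of a new root, to which we assign the set $X$. By Lemma \ref{l:shift} the result is a nested cover of $X$ of width at most $k$.
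\end{proof}

\begin{lemma}\label{l:cover}
If $\cn(G) \leq k$, then $V$ has a nested cover of width at most $k$.
\end{lemma}
\begin{proof}
We show by induction on $n$ that if $k$ cops can force a win within $n$ rounds from a position $(X,v)$, then $\Reach(X,v)$ is $k$-coverable. Let $X'$ be the first move of such a strategy, and let $P = \Reach(X\cap X',v)$. Then $P$ contains $\Reach(X,v)$, and $\partial P \subseteq X'$.

The robber can move to any $u \in P \setminus X'$, so by induction $\Reach(X',u)$ is $k$-coverable for each such $u$. (If $n=1$ there is no such $u$.) These sets have union $P \setminus X'$, and the union of any collection of them has its boundary in $X'$. Adding them one at a time, we see from Lemma \ref{l:glue} that $P \setminus X'$ is $k$-coverable. Every set between $P\setminus X'$ and $P$ also has its boundary in $X'$. Adding the vertices of $P \cap X'$ one at a time, we see that $P$ is $k$-coverable, which completes the induction.

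The robber has finitely many options in each round, so a winning strategy wins within a bounded number of rounds. Thus $\Reach(\emptyset,v)$ is $k$-coverable for every $v$. Any union of these sets has empty boundary, so by Lemma \ref{l:glue} the set $V$ is $k$-coverable.
\end{proof}

\section{Sweeping a family of sets}\label{s:sweep}
Suppose that the territory is covered by a family of sets, possibly a very large one. In this section we show how to confine the robber to one member of the family. Few new cops will be left on the digraph afterwards, and none of them will be in the members below the chosen one.

Let $P$ be a non-empty finite partially ordered set, and let $(E_s : s \in P)$ be subsets of $V$ with $E_s \subseteq E_{s'}$ whenever $s \leq s'$. For a down-closed set $I \subseteq P$ we write
\[
E(I) = \bigcup_{s \in I} E_s \quad \text{and} \quad \partial I = \partial E(I).
\]

\begin{theorem}\label{t:sweep}
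Suppose that $|\partial I| \leq b$ for every down-closed $I \subseteq P$, and that the robber's territory is contained in $E(P)$ and has its boundary in a set $F$. Then $|F|+4b$ cops, playing monotonely, can either catch the robber or reach a territory $R$ for which there are $r \in P$ and $B \subseteq V$ such that
\[
R \subseteq E_r, \qquad \partial R \subseteq F \cup B, \qquad |B| \leq 3b, \qquad B \cap E_s = \emptyset \text{ for all } s<r.
\]
\end{theorem}
\begin{proof}
We consider tuples $(I,r,J,J')$ in which $I$, $J$ and $J'$ are down-closed subsets of $P$, the element $r$ is maximal in $I$, and $I - r \subseteq J \subseteq J'$. Such a tuple \emph{controls} a territory $R$ if
\[
R \subseteq E(I), \qquad R \cap \partial J = \emptyset, \qquad \partial R \subseteq F \cup \partial I \cup \partial J \cup \partial J'.
\]
The initial territory is controlled by $(P,r,P,P)$, for any maximal element $r$ of $P$.

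\begin{claim}\label{c:step}
Suppose that $(I,r,J,J')$ controls the territory $R$, and that $I$ has a maximal element $r' \neq r$. Then $|F|+4b$ cops can reach a territory controlled by a tuple whose first entry is $I-r$ or $I-r'$.
\end{claim}
\begin{proof}[Proof of Claim]
The cops play $\partial(I-r')$, which takes at most $|F|+4b$ of them. Let $R_1$ be the new territory. By (\ref{e:play}),
\[
\partial R_1 \subseteq F \cup \partial I \cup \partial J \cup \partial J' \cup \partial(I-r').
\]
If the robber is now in $E(I-r')$, then $R_1 \subseteq E(I-r')$ by Lemma \ref{l:terr}(i). By Lemma \ref{l:terr}(ii) the term $\partial I$ can then be omitted above, and so $(I-r',r,J,J')$ controls $R_1$.

Otherwise the robber is in $E_{r'} \subseteq E(I-r) \subseteq E(J)$. Since $R_1$ is disjoint from $\partial J$, we have $R_1 \subseteq E(J) \subseteq E(J')$, and so it is the term $\partial J'$ that can be omitted. The cops now play $\partial(I-r)$, which again takes at most $|F|+4b$ of them. The new territory $R_2$ is disjoint from both $\partial(I-r)$ and $\partial(I-r')$, and
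\begin{equation}\label{e:second}
\partial R_2 \subseteq F \cup \partial I \cup \partial J \cup \partial(I-r') \cup \partial(I-r).
\end{equation}

If the robber is now in $E(I-r)$, then $R_2 \subseteq E(I-r)$. This set is contained in both $E(I)$ and $E(J)$, so $\partial I$ and $\partial J$ can be omitted from (\ref{e:second}). Hence $(I-r,\,r',\,I-r',\,I-r')$ controls $R_2$.

If not, then he is in $E_r \subseteq E(I-r')$. Thus $R_2 \subseteq E(I-r')$, and $\partial I$ can be omitted from (\ref{e:second}). Hence $(I-r',\,r,\,I-r,\,J)$ controls $R_2$.
\end{proof}

The cops apply Claim \ref{c:step} for as long as they can. Since $I$ shrinks each time, they reach a territory $R$ controlled by a tuple $(I,r,J,J')$ in which $r$ is the only maximal element of $I$. Then $R \subseteq E(I) = E_r$. Let $B = \partial I \cup \partial J \cup \partial J'$, so that $|B| \leq 3b$ and $\partial R \subseteq F \cup B$. Each of $E(I)$, $E(J)$ and $E(J')$ contains $E(I-r)$, and therefore $B$ is disjoint from $E_s$ for every $s<r$.
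\end{proof}

\section{Monotone strategies}\label{s:main}
\begin{theorem}\label{t:main}
If $k$ cops can catch the robber in a digraph $G$, then $G$ has DAG-width at most $48k^2+17k+1$.
\end{theorem}
\begin{proof}
Note that $k \geq 1$. By Lemma \ref{l:cover} there is a nested cover $(T,Q)$ of $V$ of width at most $k$. Let us say that a set $F \subseteq V$ is \emph{sparse at} a node $s$ if
\[
|F \cap Y| \leq 24k\,|\partial Y| \quad \text{for every } Y \subseteq Q_s.
\]
In particular, in this case $|F \cap Q_s| \leq 24k^2$. A territory $R$ is \emph{settled at} a node $t$ if $R \subseteq Q_t$ and $\partial R$ is sparse at every child of $t$.

The initial territory has empty boundary, so it is settled at the root. We will show that, from a territory settled at $t$, a team of $48k^2+17k+1$ cops can monotonely either catch the robber or reach a territory settled at some $r<t$. Since $T$ is finite, this will prove the theorem.

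So, let $R$ be settled at $t$. Let $W$ be the union of the sets $Q_s$ over the children $s$ of $t$, and put
\[
Z = Q_t \setminus W \quad \text{and} \quad F = \partial R \cup Z.
\]
Since $Z$ is disjoint from $W$, the set $F$ is sparse at each child of $t$, and hence at every $s<t$. By Lemma \ref{l:terr}(ii) we have $F \subseteq W \cup Z \cup \partial Q_t$, and as $|Z| \leq 1$ it follows that
\begin{equation}\label{e:F}
|F| \leq 48k^2 + k + 1.
\end{equation}
The cops first play $Z$. If $t$ is a leaf this catches the robber. Otherwise, the new territory is contained in $W$ and has its boundary in $F$.

We next identify the parts of the sets $Q_s$ in which it would be unsafe to leave further cops. For $Y \subseteq V$ let
\[
g(Y) = 12k\,|\partial Y| - |F \cap Y|.
\]
By Lemma \ref{l:submod} the function $g$ is submodular, and $g(\emptyset)=0$. For each $s<t$ let $D_s$ be a subset of $Q_s$ with $g(D_s)$ minimum and, subject to this, with $|D_s|$ maximum. The first claim collects some standard properties of such minimisers.

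\begin{claim}\label{c:min}
Let $s<t$.
\begin{enumerate}
\item[(a)] $g(A \cup D_s) \leq g(A)$ for every $A \subseteq V$.
\item[(b)] $g(Y) > g(Y \cap D_s)$ for every $Y \subseteq Q_s$ with $Y \not\subseteq D_s$.
\item[(c)] $D_{s'} \subseteq D_s$ for every $s' \leq s$.
\end{enumerate}
\end{claim}
\begin{proof}[Proof of Claim]
For (a), we have $g(A \cap D_s) \geq g(D_s)$ by the choice of $D_s$, and the result follows by submodularity. For (b), the set $Y \cup D_s$ is a subset of $Q_s$ which is larger than $D_s$. So $g(Y \cup D_s) > g(D_s)$, and again we apply submodularity. For (c), part (a) applied to $s'$ gives $g(D_s \cup D_{s'}) \leq g(D_s)$. Since $D_s \cup D_{s'} \subseteq Q_s$, this set must equal $D_s$.
\end{proof}

Let $P = \{s : s<t\}$, with the tree order, and for $s \in P$ define
\[
E_s = \begin{cases} Q_s & \text{if $s$ is a child of $t$,}\\ D_s & \text{otherwise.}\end{cases}
\]
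Then $E(P)=W$, and by Claim \ref{c:min}(c) we have $E_{s'} \subseteq E_s$ whenever $s' \leq s$.

\begin{claim}\label{c:union}
$|\partial I| \leq 4k$ for every down-closed $I \subseteq P$.
\end{claim}
\begin{proof}[Proof of Claim]
For a child $u$ of $t$, let $U$ be the union of the sets $E_s$ with $s \in I$ and $s \leq u$. As $t$ has at most two children, it is enough to show that $|\partial U| \leq 2k$. If $u \in I$ then $U = Q_u$, and $|\partial U| \leq k$. Otherwise $U$ is a union of sets $D_s$, so by Claim \ref{c:min}(a) we have $g(U) \leq g(\emptyset) = 0$. Hence
\[
12k\,|\partial U| \leq |F \cap U| \leq |F \cap Q_u| \leq 24k^2. \qedhere
\]
\end{proof}

The cops now follow the strategy of Theorem \ref{t:sweep} with $b=4k$. By (\ref{e:F}) this takes at most $48k^2+17k+1$ of them. They reach a territory $R'$ for which there are a node $r<t$ and a set $B$ such that
\[
R' \subseteq E_r \subseteq Q_r, \qquad \partial R' \subseteq F \cup B, \qquad |B| \leq 12k.
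\]
Moreover, no child $s$ of $r$ is a child of $t$, and so $B$ is disjoint from $E_s = D_s$ for each such $s$.

\begin{claim}\label{c:sparse}
$F \cup B$ is sparse at every child $s$ of $r$.
\end{claim}
\begin{proof}[Proof of Claim]
Let $Y \subseteq Q_s$. If $Y \subseteq D_s$, then $Y$ is disjoint from $B$, and the required inequality holds because $F$ is sparse at $s$. Suppose then that $Y \not\subseteq D_s$, and let
\[
\Delta = |\partial Y| - |\partial(Y \cap D_s)|.
\]
Claim \ref{c:min}(b) says that $12k\Delta > |F \cap (Y \setminus D_s)|$. In particular the integer $\Delta$ is at least $1$, and so $|B| \leq 12k\Delta$. Using the sparsity of $F$ on the set $Y \cap D_s$, we obtain
\begin{align*}
|(F\cup B) \cap Y| &\leq |F \cap Y \cap D_s| + |F \cap (Y \setminus D_s)| + |B| \\
&\leq 24k\,|\partial(Y \cap D_s)| + 12k\Delta + 12k\Delta \\
&= 24k\,|\partial Y|. \qedhere
\end{align*}
\end{proof}

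Since $\partial R' \subseteq F \cup B$, Claim \ref{c:sparse} shows that $R'$ is settled at $r$, as required.
\end{proof}

\begin{remark}
We do not know whether $\mc(G) = O(\cn(G))$, and Theorem \ref{t:KO} remains the best lower bound known to us. The second factor of $k$ in our proof comes from Claim \ref{c:sparse}, where a gain of one in the size of a boundary has to pay for the whole of $B$.
\end{remark}

\section{Applications to Kelly-width}\label{s:app}
\subsection{The inert robber}
In the \emph{inert robber game}, $k$ cops choose a sequence $X_0=\emptyset, X_1, X_2,\ldots$ of sets of at most $k$ vertices. This determines sets $S_0=V,S_1,S_2,\ldots$ of \emph{contaminated} vertices, where
\[
S_{i+1} = \Big( S_i \cup \bigcup_{v \in S_i \cap X_{i+1}} \Reach(X_i \cap X_{i+1}, v) \Big) \setminus X_{i+1}.
\]
The other vertices, which include all occupied ones, are \emph{clean}. The cops win if some $S_i$ is empty, and they play \emph{monotonely} if $S_{i+1} \subseteq S_i$ for all $i$.

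Given a linear order on $V$, the \emph{support} of a vertex $v$ is the set of all $u>v$ for which there is a path from $v$ to $u$ whose inner vertices are all smaller than $v$. We will use Kelly-width only through the following theorem.

\begin{theorem}[Hunter and Kreutzer \cite{HK08}]\label{t:HK}
For a digraph $G$ and an integer $k$ the following are equivalent:
\begin{itemize}
\item $\kw(G) \leq k$;
\item $V$ has a linear order in which every support has size at most $k-1$;
\item $k$ cops can win the inert robber game on $G$ monotonely.
\end{itemize}
\end{theorem}

If monotonicity is not required, a nested cover gives a strategy directly.

\begin{lemma}\label{l:inert}
If $\cn(G) \leq k$, then $2k+1$ cops can win the inert robber game on $G$.
\end{lemma}
\begin{proof}
Let $(T,Q)$ be the nested cover given by Lemma \ref{l:cover}. We describe recursively how to \emph{clear} a node $t$. This is a sequence of moves which starts and ends with the cops on $\partial Q_t$, during which no vertex outside $Q_t$ becomes contaminated, and after which $Q_t$ is clean. Clearing the root wins the game.

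Let $Z$ be the set of vertices of $Q_t$ that lie in no $Q_s$ with $s$ a child of $t$. If $t$ is a leaf, the cops move to $\partial Q_t \cup Z$ and back. Otherwise let $s_1$ be a child of $t$. The cops move to $\partial Q_t \cup Z \cup \partial Q_{s_1}$. The newly occupied vertices lie in $Q_t$, so contamination spreads only inside $Q_t$. They then leave all vertices except those of $\partial Q_{s_1}$, and clear $s_1$. After this, $Q_{s_1} \cup Z \cup \partial Q_t$ is clean.

If $t$ has a second child $s_2$, then this clean set contains $\partial Q_{s_2}$. So the cops can move to $\partial Q_{s_2}$ without spreading any contamination, and clear $s_2$. In either case $Q_t \cup \partial Q_t$ is now clean, and they return to $\partial Q_t$.
\end{proof}

\subsection{DAG-width does not bound Kelly-width}
Fix $n \geq 1$. We first define an acyclic digraph $D$. Take a rooted tree in which all leaves have depth $n$ and every other vertex has $n$ children, and direct its edges towards the root. Add vertices $y_1,\ldots,y_n$, and for $1 \leq i \leq n$ add an edge from every tree vertex of depth $i$ to $y_i$. For a non-leaf vertex $q$ of the tree let $C(q)$ be its set of children. If $q$ has depth $i-1$, then $\partial C(q) = \{q,y_i\}$. A \emph{port} of $D$ is a set $C(q) \cup \{\ell\}$, where $q$ is a non-leaf vertex and $\ell$ is a leaf of the tree.

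We now define digraphs $H_0,\ldots,H_n$, each with a set of vertices called its \emph{outlets}. The digraph $H_0$ is a single vertex, which is an outlet. Given $H_d$, a \emph{wing} consists of a copy of $D$ together with, for each port $A$ of this copy, a copy of $H_d$ and all edges from the outlets of that copy to $A$. We call $A$ the \emph{port of} that copy of $H_d$. The digraph $H_{d+1}$ consists of two disjoint wings and a further vertex $a$, its \emph{apex}. The outlets of $H_{d+1}$ are the copies of $y_1,\ldots,y_n$ in the two copies of $D$. There is an edge from $a$ to every other vertex of $H_{d+1}$, and an edge from every outlet to $a$.

Let $G_n = H_n$. By a \emph{piece} we mean one of the copies of $H_0,\ldots,H_n$ in $G_n$ that arise in this construction, and we take the port of $G_n$ itself to be empty. The only edges leaving a piece are those from its outlets to its port. The only edges entering it come from the apices of the larger pieces that contain it.

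\begin{theorem}\label{t:kelly}
For every $n$ there is a digraph of DAG-width at most $8$ and Kelly-width greater than $n$.
\end{theorem}
\begin{proof}
We show that $G_n$ is such a digraph.

\begin{claim}
$\mc(G_n) \leq 8$.
\end{claim}
\begin{proof}[Proof of Claim]
First observe that if a territory $R$ induces an acyclic digraph, then $|\partial R|+1$ cops can win from there. They repeatedly play the robber's current vertex. By acyclicity this vertex is never in the boundary of the next territory, so the boundary never grows.

For a piece $H$ with port $C(q) \cup \{\ell\}$ let $H^+ = V(H) \cup (C(q) \setminus \{\ell\})$, and let $G_n^+ = V$. In both cases $|\partial H^+| \leq 3$. Suppose that the territory $R$ satisfies $R \subseteq H^+$ and $\partial R \subseteq \partial H^+$, as it does initially for $H=G_n$. If $H$ is a copy of $H_0$, then $R$ is acyclic and the cops win. So let $H$ be a copy of $H_{d+1}$ with apex $a$. Let $S$ be the set obtained from $H^+$ by removing $a$ and the copies of $H_d$. Then $S$ induces an acyclic digraph, and $\partial S \subseteq \partial H^+ \cup \{a\}$.

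The cops play $\{a\}$. If the robber is then in $S$, his territory lies in $S$ and the cops win. Otherwise he is in a copy $K$ of $H_d$, from which he cannot reach any other copy of $H_d$. The cops play $\partial K^+$, using at most $7$ cops. If the robber ends this round outside $K^+$, then his territory lies in $S$, and $8$ cops win. If he ends it in $K^+$, then his new territory $R'$ lies in $K^+$. Since $\partial H^+ \cup \{a\}$ is disjoint from $K^+$, Lemma \ref{l:terr}(ii) gives $\partial R' \subseteq \partial K^+$, and the cops continue with $K$ in place of $H$.
\end{proof}

Now fix any linear order on $V$. \emph{At time} $x \in V$ we call the vertices $u \leq x$ \emph{early} and the others \emph{late}. We say that a set $A$ \emph{sees} a late vertex $u$ if there is a path from $A$ to $u$, possibly trivial, on which all vertices other than $u$ are early.

\begin{claim}\label{c:sees}
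For each $j \in \{0,\ldots,n\}$ there is a piece $H$ which is a copy of $H_{n-j}$ and such that, at every time $x \in V(H)$, the port of $H$ sees at least $j$ vertices outside $H$.
\end{claim}
\begin{proof}[Proof of Claim]
For $j=0$ take $H=G_n$. Suppose that $H$ satisfies the claim for some $j<n$, and let $A$ be its port and $a$ its apex. Let $z$ be the largest vertex of $H$, and consider the copy of $D$ in a wing of $H$ that does not contain $z$.

For each non-leaf tree vertex $p$ of this copy, let $f(p)$ be the smallest vertex of $C(p)$, and choose $q$ so that $f(q)$ is as large as possible. Let $p_0$ be the root of the tree, and let $p_i = f(p_{i-1})$ for $1 \leq i \leq n$. Let $K$ be the copy of $H_{n-j-1}$ with port $A' = C(q) \cup \{p_n\}$, and consider a time $x \in V(K)$.

If $x<f(q)$, then $A'$ sees all $n$ vertices of $C(q)$, which is enough. Otherwise $p_1,\ldots,p_n$ are all early. Since $p_np_{n-1}\ldots p_1$ is a path starting in $A'$, and $p_i$ sends an edge to $y_i$, the set $A'$ sees every $y_i$ that is late. If all $n$ of them are late, we are again done.

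So suppose that some $y_i$ is early. It sends an edge to every vertex of $A$, and so $A'$ sees everything that $A$ sees. As $x \in V(H)$, this includes $j$ vertices outside $H$. It also sends an edge to $a$. If $a$ is late, then $A'$ sees $a$. If $a$ is early, then $A'$ sees $z$, which is late because $x<z$. In both cases $A'$ sees a further vertex, which lies in $H$ but not in $K$. Thus $K$ satisfies the claim for $j+1$.
\end{proof}

For $j=n$ the piece given by Claim \ref{c:sees} is a single vertex $v$, which sends an edge to every vertex of its port. Every vertex seen by this port at time $v$ therefore lies in the support of $v$. So in every linear order some support has size at least $n$, and $\kw(G_n)>n$ by Theorem \ref{t:HK}.
\end{proof}

Since $\cn(G_n) \leq \mc(G_n) \leq 8$, Lemma \ref{l:inert} and Theorem \ref{t:HK} show that Theorem \ref{t:main} has no analogue for the inert robber.

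\begin{cor}\label{c:inert}
For every $n$ there is a digraph on which $17$ cops can win the inert robber game, but on which $n$ cops cannot win it monotonely.
\end{cor}

\end{document}
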